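\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

 \def\G{{\Gamma}}
 \def\S{{\Sigma}}
 \def\s{{\sigma}}
 \def\th{{\theta}}
 \def\p{{\partial}}
 \def\ra{{\rightarrow}}
 \def\h{{\mathbb H^3}}
 \def\z{{\mathbb Z}}
 \def\vol{{\rm vol}}
 \def\area{{\rm area}}
 \def\per{{\rm Per}}
 \def\rank{{\rm rank}\,}
 \def\inn{{\rm int}\,}
 \def\qed{{\hfill$\diamondsuit$}\vspace{3mm}}
 \def\pf{{\noindent{\bf Proof.\hspace{2mm}}}}

\begin{center}
{\bf Heegaard Splittings, Rank and Singular Surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}. We show that the Heegaard genus of a closed
orientable hyperbolic 3-manifold is at most quadratic in the rank of its
fundamental group, and that a singular essential surface of genus $h$
forces either an embedded incompressible surface or a Heegaard surface of
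genus at most linear in $h$.

\vspace{10mm}
The rank of a group is the least number of elements that generate it. For a
closed orientable 3-manifold, the rank of the fundamental group is at most
the Heegaard genus, and Waldhausen asked whether the two numbers agree. They
need not [BZ] [SW], even for hyperbolic manifolds [Li]. The problem that
remains is how large the genus can be when the rank is given. A second
problem comes from the virtual Haken theorem [A2]. An incompressible surface
in a finite cover projects to a singular essential surface, and one would
like to know what its genus says about the embedded surfaces downstairs.

Biringer and Souto [BS] bound the genus of a hyperbolic manifold by a
function of its rank and its injectivity radius, and they point out that no
bound in terms of the rank alone was known. For arithmetic manifolds the
injectivity radius can be dropped [Z]. For the relation of this problem to
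cost and to Property $\tau$, see [AN] [La]. On the second problem the
closest result is that of Agol, Culler and Shalen [ACS]: a closed orientable
hyperbolic 3-manifold $M$ with a surface subgroup of genus $h$ contains an
incompressible surface of genus at most $h$, provided that $H_1(M;\z_2)$ has
dimension at least $4h-1$.

In [MMZ], following Casson and Gordon [CG], lifted Heegaard surfaces are
compressed until they become essential. We too shall compress surfaces on
both sides, but we start from submanifolds built around the convex hull of a
generating set. The group theory is taken from Scott's proof that 3-manifold
groups are coherent [Sc]. The area estimate is a variant of shrinkwrapping
[CaG] [So], and it uses a curvature bound of the kind known for two-convex
sets [PP].

We now state the results. Throughout, $M=\h/\G$ is a closed orientable
hyperbolic 3-manifold and $\pi:\h\ra M$ is the projection. The letter $C$
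denotes constants which depend on nothing, in particular not on $M$. If $Q$
is a compact connected orientable 3-manifold, $g(Q)$ is the least number of
1-handles in a handle decomposition of $Q$ with one 0-handle. For closed $Q$
this is the Heegaard genus. For disconnected $Q$ we add over the components.

\begin{thm}\label{rank}
If $\G$, or any subgroup of finite index in $\G$, is generated by $r$
elements, then $g(M)\leq Cr^2$.
\end{thm}

Note that there is no hypothesis on the injectivity radius. It follows that
$g(M)\leq Cg(N)^2$ whenever a closed orientable 3-manifold $N$ maps to $M$
with nonzero degree. We have not been able to decide whether $r^2$ can always
be replaced by $r$. The next theorem shows that it can when $M$ is not Haken.

\begin{thm}\label{surface}
Suppose that $\G$ has a subgroup which is generated by $r$ elements and is
not free. Then either $g(M)\leq Cr$, or $M$ contains an embedded closed
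orientable incompressible surface of genus at most $Cr$.
\end{thm}

For a surface subgroup of genus $h$ we may take $r=2h$. The statement is
then an analogue of the torus theorem in every genus. It replaces the
homological hypothesis of [ACS] by one on the Heegaard genus, at the cost of
a constant factor. If $M$ is not Haken, it says that every subgroup of rank
less than $g(M)/C$ is free. In particular every incompressible surface in
every finite cover of such an $M$ has genus at least $g(M)/2C$.

Both theorems are cases of the following one. We call a group {\it
indecomposable} if it is finitely generated, not cyclic, and not a
nontrivial free product.

\begin{thm}\label{carry}
Let $A\leq\G$ be indecomposable of rank $r$. There is a compact connected
submanifold $V\subset M$, with boundary empty or incompressible in $M$, such
that $A$ is conjugate into $\pi_1(V)$ and $g(V)\leq Cr^2$. If every subgroup
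of $A$ of rank less than $r$ is free, then $V$ can be chosen with
$g(V)\leq Cr$.
\end{thm}

We shall use three standard facts about $g$. Attaching a 1-handle raises it
by at most one, and attaching any other handle does not raise it. The total
genus of $\p Q$ is at most $b_1(Q)\leq g(Q)$. Finally $g$ is additive under
connected sum and boundary connected sum, by Haken's lemma and its version
for disks [CG, Lemma 1.1], so cutting along a disk does not raise it. Hence
\begin{equation}\label{compress}
\mbox{compressing $\p Q$ along a disk on either side does not raise $g(Q)$.}
\end{equation}

\noindent{\bf Proof of Theorems \ref{rank} and \ref{surface} from Theorem
\ref{carry}.\hspace{2mm}} A subgroup $A$ of finite index is indecomposable
and has $H_3(A)\neq0$. If $\p V\neq\emptyset$ then $V$ is aspherical and all
its covers have $H_3=0$. So $V=M$, which proves Theorem \ref{rank}. For
Theorem \ref{surface}, let $A$ be a non-free subgroup of least rank. It is
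indecomposable by Grushko's theorem, so we get $V$ with $g(V)\leq Cr$.
Either $V=M$, or any component of $\p V$ is the required surface. \qed

The plan for Theorem \ref{carry} is as follows. We write $A$ as a quotient
of a free product $H$ of simpler groups. We let the convex hull of the
generators grow, keeping the area of its frontier linear in $r$, until the
first new relation of $H$ appears. The part of $M$ covered before that
moment may have huge volume, but we show that it adds at most $Cr$ to the
genus. Once the relation has appeared, no sequence of compressions can lose
$A$. We begin with this last point, which is Scott's argument.

\begin{lem}\label{scott}
Let $A\leq\G$ be indecomposable of rank $s$. There is an epimorphism
$$\phi:H=A_1*\cdots*A_k*F\ \ra\ A$$
with the following properties. The group $F$ is free, the $A_j$ are
indecomposable subgroups of $A$ of rank less than $s$ on which $\phi$ is the
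inclusion, and $\sum\rank A_j+\rank F=s$. The map $\phi$ is not injective.
If $\phi$ factors through an epimorphism $H\ra G$ which is not injective,
then $G$ is indecomposable.
\end{lem}

\pf We use Stallings' form of Grushko's theorem [St] [Sc]: if a group
$A_1*\cdots*A_k*F$ maps onto $G_1*\cdots*G_m$, and each $A_j$ maps into a
conjugate of some $G_i$, then the group is a free product $H_1*\cdots*H_m$
with $H_i$ mapping onto $G_i$.

Let $\kappa(H)$ be the number of indecomposable or infinite cyclic factors
in a Grushko decomposition of a torsion-free group $H$. Consider
epimorphisms $\phi:H\ra A$ with $H$ torsion-free of rank $s$ and
$\kappa(H)\geq2$, which are injective on each indecomposable factor. The
free group of rank $s$ gives one. Choose one with $\kappa(H)$ least. Only
the last property needs proof.

The group $G$ is not cyclic, so suppose that $G=G_1*G_2$ nontrivially. Each
$A_j$ embeds in $G$, hence in a conjugate of a factor. So $H=H_1*H_2$ with
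$H_i$ mapping onto $G_i$, and we may assume that $H_1\ra G_1$ is not
injective. Put $B=\phi(H_1)$. As $B*H_2$ maps onto $A$, we have $\rank
B=\rank H_1$, and $B*H_2\ra A$ is one of the epimorphisms under
consideration. Apply Stallings' theorem to $H_1\ra B$ and a Grushko
decomposition of $B$. It gives $\kappa(B)\leq\kappa(H_1)$. If equality held,
each factor of $B$ would be the image of a single indecomposable or cyclic
factor of $H_1$. Since $\phi$ is injective on such a factor, it would be
injective on $H_1$. So $\kappa(B*H_2)<\kappa(H)$, a contradiction. \qed

Fix such a $\phi$ for each indecomposable $A\leq\G$. We say that a compact
submanifold $Y\subset M$ {\it holds} $A$ if, for some component $Y_0$, there
is a non-injective homomorphism $H\ra\pi_1(Y_0)$ whose composition with
$\pi_1(Y_0)\ra\G$ is conjugate to $\phi$. Then $A$ is conjugate into the
image of $\pi_1(Y_0)$, so $Y_0$ does not lie in a ball. Any submanifold
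containing $Y$ also holds $A$. Cutting $Y_0$ along a disk splits
$\pi_1(Y_0)$ as a free product, and by Lemma \ref{scott} the image of $H$ is
conjugate into one of the pieces. Hence
\begin{equation}\label{hold}
\mbox{if $Y$ holds $A$, it still does after $\p Y$ is compressed on either
side.}
\end{equation}

We turn to the geometry. Area means 2-dimensional Hausdorff measure. A
subgroup is {\it virtually conjugate} into another if one of its finite
index subgroups is conjugate into it. Fix a point $p\in\h$. Let $S$ be a
finite set of nontrivial elements of $\G$ and $F(S)$ the free group on $S$.
If a set $E\subset M$ contains the loops $\pi([p,ap])$, $a\in S$, they define
a homomorphism $\th:F(S)\ra\pi_1(E)$. An {\it $S$-domain} is a triple
$(E,W,\S)$ such that
\begin{itemize}
\item $E\subset M$ is compact and path connected, and contains these loops;
\item $W\subset E$ is open in $M$, and $\S$ is a closed set containing the
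frontiers of $E$ and $W$;
\item for each component $D$ of $W-\S$, the image of $\pi_1(D)$ in
$\pi_1(E)$ is virtually conjugate into $\th(F(S))$.
\end{itemize}
Its {\it size} is $\area(\S)+\vol(E-W)$. If $S'\subset S$, the termwise
union of an $S$-domain and an $S'$-domain is an $S$-domain, whose size is at
most the sum of the two sizes.

\begin{lem}\label{sweep}
Let $S$ consist of $s$ nontrivial elements which generate an indecomposable
group $A\leq\G$. There are $S$-domains $(E_i,W_i,\S_i)$, $0\leq i\leq n$, of
size at most $Cs$, such that $\vol(E_0)\leq Cs$,
$\vol(E_i-E_{i-1})\leq Cs$, and $\th:F(S)\ra\pi_1(E_n)$ factors through $A$.
\end{lem}

\pf We may replace $p$ by any convenient point $q$. Indeed, add to both $E$
and $\S$ the images of the geodesic triangles $(p,q,aq)$ and $(p,aq,ap)$,
$a\in S$. This raises the size by at most $2\pi s$ and makes the
homomorphisms defined by $p$ and by $q$ conjugate.

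If $A$ preserves a plane $\Pi$, then $\Pi/A$ is a closed surface of area at
most $2\pi s$. We take $q\in\Pi$, $n=0$, $E_0=\S_0=\pi(\Pi)$ and
$W_0=\emptyset$. From now on assume that $A$ preserves no plane.

{\it The polyhedra.} Choose $q$ to minimize $\sum_{a\in S}d(q,aq)^2$. This
is possible because $A$ fixes no point at infinity. Map the Cayley tree of
$F(S)$ equivariantly to $\h$, sending the identity to $q$ and edges to
geodesic segments. Let $P_t$ be the convex hull of the image of the ball of
radius $t$ about the identity. It is a compact polyhedron which grows
continuously with $t$.

By the choice of $q$, the vectors at $q$ representing the segments
$[q,a^{\pm1}q]$ add up to zero. So $q$ lies in the relative interior of
$P_1$. Now $P_1$ is not a segment, for then $A$ would preserve a line. If
$P_1$ is a polygon in a plane $\Pi$, choose $a\in S$ with $a\Pi\neq\Pi$. The
polygon $aP_1$ has the point $aq\in\Pi$ in its relative interior, so edges
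of the tree leave $aq$ on both sides of $\Pi$. In every case,
$q\in\inn P_t$ for all $t>1$.

Since $P_1$ has at most $2s$ vertices, its boundary is made of at most $4s$
triangles (counting both sides if $P_1$ is flat). Volume in $\h$ is at most
half of boundary area. So we can fix $t_0>1$ with
$\area(\p P_{t_0})+\vol(P_{t_0})\leq7\pi s$.

{\it A minimization.} We use the basic theory of sets of finite perimeter
[Ma], in particular compactness, lower semicontinuity, and the inequality
$\per(U\cup U')+\per(U\cap U')\leq\per(U)+\per(U')$. For $U\subset M$ and
$t\geq t_0$ put
$$J(U)=\per(U)+\vol(U),\qquad f(t)=\min\{J(U):U\supset\pi(P_t)\},$$
where inclusion is up to measure zero. Then $f$ is nondecreasing and
$f(t_0)\leq7\pi s$. By compactness and semicontinuity it is continuous from
the left.

Fix $t$, let $U$ realize $f(t)$, and let $Z_\delta$ be the
$\delta$-neighborhood of $Z=\pi(P_t)$. We have
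$$\per(U\cup Z_\delta)\leq\per(U)+\per(Z_\delta)-\per(U\cap Z_\delta).$$
As $\delta\ra0$ the sets $U\cap Z_\delta$ converge to $Z$, so
$\liminf\per(U\cap Z_\delta)\geq\per(Z)$. Since $Z$ is a polyhedron equal to
the closure of its interior, $\vol(Z_\delta-Z)=\delta\,\per(Z)+O(\delta^2)$.
The coarea formula then gives $\liminf\per(Z_\delta)\leq\per(Z)$. So
$J(U\cup Z_\delta)$ is arbitrarily close to $f(t)$ for suitable $\delta>0$.
In particular $f$ is continuous.

Choose $\delta$ with $J(U\cup Z_\delta)\leq f(t)+1$, and choose
$\rho<\delta/2$ less than the injectivity radius of $M$. Let $u\geq0$ be a
smooth function supported in $Z_\delta$ and equal to a large constant on
$Z_\rho$. Let $E$ minimize $J(E)-\int_Eu$. Comparison with $U\cup Z_\delta$
gives $J(E)\leq f(t)+1$. By regularity theory (see [Ma] [ZZ]), $E$ is a
smooth compact submanifold. The principal curvatures of its boundary, taken
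positive for a ball, satisfy $k_1+k_2=u-1\geq-1$.

Let $B$ be a ball of radius $\rho$ centered in $Z$. The divergence theorem,
applied to a radial field of length at most one which is the unit normal on
$\p B$, gives $\per(B)-\per(E\cap B)\leq b\,\vol(B-E)$ with $b=b(\rho)$. If
the large constant exceeds $b+1$, comparison with $E\cup B$ shows that
$B\subset E$. So $Z\subset\inn E$. We discard the components of $E$ which do
not contain $Z$.

{\it The area estimate.} Write $P=P_t$. Let $X\ra E$ be the covering which
corresponds to $\th(F(S))$. Lift $\pi|P$ to a local isometry $\iota:P\ra X$
taking $q$ to the base point. The loops $\pi([q,aq])$ lift to closed loops
in $X$. Their union lies in $\iota(\inn P)$, because
$[q,aq)\subset\inn P$ and $\iota(aq)=\iota(q)$. Every vertex of $P$ is joined
to $q$ within $P$ by the image of a path in the tree, so $\iota$ takes it
into this union. Thus the closed set
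$$X'=X-\iota(\inn P)$$
contains the image of no vertex of $P$.

We claim that $X'$, with its path metric, is locally CAT$(-3/4)$. By [ABB], a
Riemannian 3-manifold with boundary has curvature at most $\kappa$ if this
bound holds for the sectional curvatures of the interior, and for the Gauss
curvature of the boundary at the points where $k_1,k_2\leq0$. At such a point
of $\p X$ we have $k_1k_2\leq1/4$, so the Gauss curvature is at most $-3/4$.
This proves the claim away from $\iota(P)$. It also shows that $E$ is locally
CAT$(-3/4)$.

Near a point of $X'\cap\iota(P)$, the set $\iota(\inn P)$ is a finite union
of open half spaces and open convex wedges. So $X'$ is locally the hyperbolic
cone on a spherical polyhedron $\Lambda$, the complement in $S^2$ of finitely
many open lunes and hemispheres. By [BH, II.3.14] it suffices to show that
$\Lambda$ is CAT$(1)$. The links in $\Lambda$ are subsets of a circle of
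length $2\pi$. By [BH, II.5.4] it remains to exclude an isometrically
embedded circle of length less than $2\pi$. Such a circle is a simple polygon
in an open hemisphere, and it bounds a disk there. Each removed lune or
hemisphere is connected, misses the polygon, and has two antipodal points in
its closure. So it misses the disk, and the disk lies in $\Lambda$. But then
the polygon can be shortened at a convex corner of the disk. This proves the
claim.

The manifold $E$ is aspherical, hence irreducible, and $\pi_1(E)$ contains no
$\z^2$. Either $E=M$, or $\inn E$ is hyperbolic by Thurston's theorem [T].
Since $\pi_1(X)$ is finitely generated, the tameness theorem [A1] [CaG] shows
that $\inn X$ is the interior of a compact manifold. So there is a compact
core $K\subset\inn X$ with $\iota(P)\subset\inn K$. As $b_1(K)\leq s$, the
total genus of $\p K$ is at most $s$.

The components of $X'$ are complete, so their universal covers are
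CAT$(-3/4)$. Any sphere in $\p K$ is therefore null-homotopic in $X'$. Give
the other components of $\p K$ one-vertex triangulations, with at most $4s$
triangles in all, and homotope the edges to geodesics of $X'$. By
Reshetnyak's theorem [R], a geodesic triangle in a CAT$(-3/4)$ space bounds a
1-Lipschitz image of its comparison triangle, whose area is less than
$4\pi/3$. So $\p K$ is homologous in $X'$ to a cycle $z$ whose support $|z|$
has area at most $17s$.

Adding this homology to $K$ gives a 3-chain in $X$ with boundary $z$. Its
degree is locally constant off $|z|$, and equals $1$ on $\iota(\inn P)$. Let
$\hat W\subset X-|z|$ be the open set on which the degree is nonzero. It has
compact closure, misses $\p X$, and has its frontier in $|z|$. Let
$W\subset E$ be its image, and let $\S$ be the union of $\p E$ and the image
of $|z|$. The frontier of $W$ lies in the image of $|z|$, so
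$\per(W)\leq17s$.

If $D$ is a component of $W-\S$, its preimage in $\hat W$ is a nonempty
finite covering of $D$ contained in $X$. So the image of $\pi_1(D)$ is
virtually conjugate into $\pi_1(X)=\th(F(S))$, and $(E,W,\S)$ is an
$S$-domain. Since $W\supset\pi(\inn P)$, we have $J(W)\geq f(t)\geq J(E)-1$.
That is,
\begin{equation}\label{size}
\per(E)+\vol(E-W)\leq\per(W)+1\leq17s+1.
\end{equation}
So the size is at most $Cs$.

{\it The sequence.} The group $A$ is finitely presented [Sc]. For large $t$
the relators are traced by closed paths in the convex set $P_t$, and then
$\th$ factors through $A$. Choose $t_0<t_1<\cdots<t_n$ with $t_n$ this large
and $f(t_i)\leq f(t_{i-1})+1$. Let $(E_i,W_i,\S_i)$ be the domain constructed
for $t_i$. Then $\vol(E_0)\leq f(t_0)+1\leq Cs$. Since $E_i\cap E_{i-1}$
contains $\pi(P_{t_{i-1}})$, we have
$$\vol(E_i\cap E_{i-1})\geq f(t_{i-1})-\per(E_i)-\per(E_{i-1}),$$
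while $\vol(E_i)\leq f(t_{i-1})+2$. By (\ref{size}),
$\vol(E_i-E_{i-1})\leq Cs$. \qed

A domain can have very long thin arms, and its topology is not controlled by
its size. To deal with this we push it into a triangulation. Fix $\mu>0$ such
that $2\mu$ is a Margulis constant. The points of $M$ which lie on an
essential loop shorter than $\mu$ form a union of open solid tori. Their
lifts to $\h$ are convex and at distance at least $\mu/2$ from one another.
Breslin's construction [Br], run with a much smaller Margulis constant, gives
a geodesic triangulation of $M$ with simplices of diameter less than $\mu/2$,
in which every tetrahedron not contained in these solid tori is bilipschitz
to the standard one with a universal constant.

We pass to the barycentric subdivision. For each of the solid tori $T$, the
barycenters of the simplices which meet $T$ span a subcomplex, which we call
a {\it tube}. Distinct tubes are disjoint. The simplices meet $T$ in convex
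sets, so by the nerve theorem the tube is homotopy equivalent to $T$, and its
regular neighborhood is a solid torus. A tetrahedron of the subdivision which
lies in no tube is called {\it thick}. Thick tetrahedra are uniformly
bilipschitz to the standard one, so their volumes have a universal positive
lower bound.

A {\it region} is a union of thick tetrahedra together with all the tubes
that they meet. Let $R$ be a region and $Q$ a regular neighborhood of it. We
say that $R$ holds $A$ if $Q$ does, and we put
$$c(R)=g(Q)+(\mbox{total genus of }\p Q)
+(\mbox{number of components of }\p Q).$$
Adding a thick tetrahedron to $R$, with its tubes, adds at most four disjoint
solid tori and fifteen handles to $Q$. So
\begin{equation}\label{add}
\mbox{adding one thick tetrahedron raises $c(R)$ by at most $C$.}
\end{equation}
Let $R^+$ be the union of $R$, all the tubes, and the 1-skeleton. Then
$\pi_1(R^+)$ is the free product of a free group and the fundamental groups
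of the components of $R$. The next lemma is the deformation argument of
Federer and Fleming [FF].

\begin{lem}\label{push}
Let $R$ be a region and $(E,W,\S)$ an $S$-domain of size at most $b$. There
are regions $R\subset R_0\subset R_1$ and a homomorphism
$\bar\th:F(S)\ra\pi_1(R_1^+)$ with the following properties.

\noindent{\rm(a)} $R_0$ is obtained from $R$ by adding at most $Cb$ thick
tetrahedra, and $R_1$ is the union of $R_0$ and some components of $M-R_0$.

\noindent{\rm(b)} $\bar\th$ factors through $\th$, and its composition with
$\pi_1(R_1^+)\ra\G$ is conjugate to the natural map. For each component $N$
in {\rm(a)}, the image of $\pi_1(N)$ in $\pi_1(R_1^+)$ is virtually conjugate
into $\bar\th(F(S))$.

\noindent{\rm(c)} A thick tetrahedron with more than half of its volume in
$E$ lies in $R_1$. A thick tetrahedron of $R_1$ which is not in $R_0$
contains a connected subset of $E-\S$ with more than $3/4$ of its volume.
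\end{lem}

\pf Identify a thick tetrahedron $\s$ with the standard one. For $x$ in a
fixed central ball, project $\S\cap\s$ radially from $x$ to $\p\s$. The
projection multiplies area at a point $y$ by at most $C|x-y|^{-2}$, which is
integrable in $x$. So the mean area of the shadow is at most
$C\,\area(\S\cap\s)$.

Call $\s$ {\it light} if $\area(\S\cap\s)<\epsilon$, where $\epsilon$ is a
small universal constant. In each light $\s$ we can choose a point
$x_\s\notin\S$ whose shadow covers less than half of each face, and such that
the cone from $x_\s$ on the unshadowed part of $\p\s$ has more than $3/4$ of
the volume of $\s$. This cone lies in one component of $\s-\S$, which we call
the {\it main part} of $\s$. In each face $\tau$ of a light tetrahedron choose
an interior point $y_\tau$ which is unshadowed from each light side. The
segments $[x_\s,y_\tau]$ lie in the main parts.

Form $R_0$ by adding to $R$ the thick tetrahedra which are not light, and the
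light ones whose main part lies in $E-W$. There are at most $Cb$ of these.
Let $N$ be a component of $M-R_0$. Paths and loops in $N$ can be pushed off
the tubes and the 1-skeleton. So the segments $[x_\s,y_\tau]$ in $N$ contain
a connected graph which passes through every $x_\s$ in $N$ and whose loops
generate $\pi_1(N)$. This graph, and the main parts of all thick tetrahedra
of $N$, lie in a single component $D$ of $M-\S$. By the choice of $R_0$,
either $D\subset W$ or $D\cap E=\emptyset$. Let $R_1$ be the union of $R_0$
and the components $N$ of the first kind. Then (a) and (c) hold.

Let $\s$ be a thick tetrahedron not in $R_1$. Its main part misses $E$, so
the segments $[x_\s,y_\tau]$ miss $E$. Project from $x_\s$ in every such $\s$,
and then from $y_\tau$ in every face $\tau$ not in $R_1^+$. This defines a
map $E\ra R_1^+$ which is homotopic in $M$ to the inclusion and is the
identity on $E\cap R_1^+$. Let $\bar\th$ be the composition of $\th$ with the
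induced homomorphism. If $N$ is of the first kind, its graph lies both in
$D\subset W-\S$ and in $R_1^+$. So (b) follows from the definition of a
domain. \qed

The components added in passing from $R_0$ to $R_1$ may be very large. The
next lemma says when they cost nothing.

\begin{lem}\label{fill}
Let $R_0\subset R_1$ be regions, with $R_1$ the union of $R_0$ and some
components of $M-R_0$. Suppose that $R_0$ holds $A_1,\dots,A_k$, $k\geq0$.
Let $G\leq\pi_1(R_1^+)$ be a free product of a free group and of groups which
map isomorphically onto conjugates of the $A_j$ in $\G$. If the image of the
fundamental group of each added component is virtually conjugate into $G$,
then $c(R_1)\leq c(R_0)$.
\end{lem}

\pf Let $Q_0$ be a regular neighborhood of $R_0$. Then $R_1$ has a regular
neighborhood $Q_1=Q_0\cup U$, where $U$ is a union of components of
$\overline{M-Q_0}$. Let $Y\subset\inn Q_0$ be a slightly smaller copy of
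$Q_0$. It holds each $A_j$ and is disjoint from $U$.

Compress the surface $\p U\cup\p Y$ in $Q_1$, along disks whose interiors
miss it, for as long as possible. We obtain disjoint submanifolds $U'$ and
$Y'$ of $Q_1$. By (\ref{hold}), $Y'$ holds each $A_j$. By (\ref{compress}),
$$g(\overline{Q_1-U'})\leq g(Q_0).$$
A component of $\p U$ of genus $h$ gives rise to at most $\max(1,h)$
components of $\p U'$. Since $\p Q_0$ is the disjoint union of $\p Q_1$ and
$\p U$, it is now enough to prove the following claim. {\it Each component
$V$ of $U'$ is, after its boundary spheres are capped off, either $S^3$ or an
$I$-bundle over a closed surface.} Indeed, such a $V$ can be attached along
its whole boundary using at most one 1-handle for each component of $\p V$.
So $g(Q_1)-g(Q_0)$ is at most the total genus of $\p U$ plus the number of
its components.

By the loop theorem and an innermost disk argument, $\pi_1(V)$ injects into
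the fundamental group of its component of $Q_1$, hence into $\pi_1(R_1^+)$.
Compressions do not enlarge the images of the fundamental groups of the
components of $U$. So $\pi_1(V)$ is virtually conjugate into $G$.

Cap off the boundary spheres of $V$, and suppose that the result is not
$S^3$. Let $V_1$ be a prime summand. Spheres separate $M$, so $V_1$ is
irreducible. It either has nonempty incompressible boundary or, being a
closed summand of $M$, is homeomorphic to $M$. Thus $\pi_1(V_1)$ is
torsion-free and all its finite index subgroups are indecomposable [He]. By
Kurosh's theorem, one of these subgroups is conjugate into a factor of $G$
which maps isomorphically onto a conjugate of some $A_j$. It follows that
$\pi_1(V_1)$ injects into $\G$ and is virtually conjugate into $A_j$.

In particular no prime summand of $V$ lies in a ball of $M$. As $M$ is
irreducible, there is only one summand, and filling the boundary spheres of
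$V$ with balls of $M$ gives a copy of $V_1$ in $M$. The component $Y_0$ of
$Y'$ which holds $A_j$ misses $V$ and lies in no ball, so it misses $V_1$.
Hence $\p V_1$ is nonempty, and it is incompressible in $M$.

Let $\G$ act on the tree dual to $\p V_1$. The group $\pi_1(V_1)$ is the
stabilizer of a vertex $v$ lying over $V_1$. The group $A_j$ is conjugate
into the image of $\pi_1(Y_0)$, so it fixes a vertex lying over a component
of $M-V_1$. Thus a finite index subgroup of $\pi_1(V_1)$ fixes both $v$ and
another vertex, and so fixes an edge at $v$. This means that the fundamental
group of a component of $\p V_1$ has finite index in $\pi_1(V_1)$. By
[He, Theorem 10.5], $V_1$ is an $I$-bundle over a closed surface. \qed

We can now carry out the inductive step.

\begin{lem}\label{step}
Let $A\leq\G$ be indecomposable of rank $s$, and let
$\phi:H=A_1*\cdots*A_k*F\ra A$ be the map fixed above. If a region $R$ holds
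$A_1,\dots,A_k$, then some region $R'\supset R$ holds $A$ and has
$c(R')\leq c(R)+Cs$.
\end{lem}

\pf Let $S_j$ be a generating set of $A_j$ of least size. Let $S$ be the
union of the $S_j$ and the image of a basis of $F$. Then $S$ has $s$ elements
and generates $A$, and $H$ is a quotient of $F(S)$.

Let $(E^j,W^j,\S^j)$ be the last of the $S_j$-domains given by Lemma
\ref{sweep}. Apply Lemma \ref{push} to $R$ and the first of these domains.
The map $\bar\th$ factors through $A_1$ and lifts its inclusion in $\G$, up
to conjugacy. So its image maps isomorphically onto a conjugate of $A_1$. By
(\ref{add}) and Lemma \ref{fill}, the resulting region $R_1$ has
$c(R_1)\leq c(R)+C\,\rank A_1$. Repeat this with $j=2,\dots,k$ in turn. We
get a region $R^*\supset R$ with $c(R^*)\leq c(R)+Cs$, which contains every
thick tetrahedron having more than half of its volume in one of the $E^j$.

Now let $(E_i,W_i,\S_i)$, $0\leq i\leq n$, be the $S$-domains given by Lemma
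\ref{sweep}. Let $(E_i^*,W_i^*,\S_i^*)$ be the union of $(E_i,W_i,\S_i)$ with
all the $(E^j,W^j,\S^j)$. It is an $S$-domain of size at most $Cs$, and
$F(S)\ra\pi_1(E_i^*)$ factors through $H$. Apply Lemma \ref{push} to $R^*$
and this domain, and call the larger of the two resulting regions $T_i$. We
obtain homomorphisms
$$\psi_i:H\ra\pi_1(T_i^+)$$
which lift $\phi$ up to conjugacy. The last one factors through $A$, so it is
not injective. Let $i$ be the first index for which $\psi_i$ is not
injective. By Lemma \ref{scott} its image is indecomposable, and so is
conjugate into the fundamental group of a component of $T_i$. Hence $T_i$
holds $A$.

Put $T_{-1}=R^*$ and $E_{-1}=\emptyset$. If $i>0$ then $\psi_{i-1}$ is
injective, and Lemma \ref{fill} applies with $G=\psi_{i-1}(H)$. So in every
case $c(T_{i-1})\leq c(R^*)+Cs$.

It remains to count the thick tetrahedra $\s$ which lie in $T_i$ but not in
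$T_{i-1}$. By Lemma \ref{push}, all but $Cs$ of them contain a connected
subset of $E_i^*-\S_i^*$ with more than $3/4$ of their volume. This subset
misses the frontiers of $E_i$ and of the $E^j$, so it lies in one of these
sets. It does not lie in an $E^j$, because $\s$ is not in $R^*$. So it lies
in $E_i$. On the other hand at most half of the volume of $\s$ lies in
$E_{i-1}$, because $\s$ is not in $T_{i-1}$. Thus at least a quarter of the
volume of $\s$ lies in $E_i-E_{i-1}$. This set has volume at most $Cs$, so
there are at most $Cs$ tetrahedra $\s$ in all.

The region $R'=T_{i-1}\cup T_i$ holds $A$, and by (\ref{add}) it has
$c(R')\leq c(T_{i-1})+Cs\leq c(R)+Cs$. \qed

\noindent{\bf Proof of Theorem \ref{carry}.\hspace{2mm}} Let $C_0$ be the
constant of Lemma \ref{step}. We show by induction on $s$ that, if $A\leq\G$
is indecomposable of rank $s$, then every region $R$ lies in a region $R'$
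which holds $A$ and has $c(R')\leq c(R)+C_0s^2$. The ranks $s_j$ of the
groups $A_j$ satisfy $s_j\leq s-1$ and $\sum s_j\leq s$. Apply the inductive
hypothesis to $A_1,\dots,A_k$ in turn, and then apply Lemma \ref{step}. The
total increase in $c$ is at most
$$C_0\sum s_j^2+C_0s\ \leq\ C_0s(s-1)+C_0s\ =\ C_0s^2.$$

Now let $A$ have rank $r$. Starting from the empty region, we find a
submanifold $Q$ which holds $A$ and has $g(Q)\leq C_0r^2$. If every subgroup
of $A$ of smaller rank is free, then $k=0$, and a single application of Lemma
\ref{step} gives $g(Q)\leq C_0r$.

Compress $\p Q$ in $M$, on both sides, for as long as possible. By
(\ref{compress}) this does not raise $g$, and by (\ref{hold}) some component
of the result holds $A$. This component lies in no ball, so each of its
boundary spheres bounds a ball on the other side. Fill in these balls, and
call the result $V$. Then $\p V$ is empty or incompressible in $M$, the group
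$A$ is conjugate into $\pi_1(V)$, and $g(V)\leq g(Q)$. \qed

\begin{center}
{\bf References}
\end{center}

\noindent [AN] M. Ab\'ert and N. Nikolov, Rank gradient, cost of groups and
the rank versus Heegaard genus problem, J. Eur. Math. Soc. 14 (2012)
1657--1677.

\noindent [A1] I. Agol, Tameness of hyperbolic 3-manifolds,
arXiv:math/0405568.

\noindent [A2] I. Agol, The virtual Haken conjecture, with an appendix by
I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013) 1045--1087.

\noindent [ACS] I. Agol, M. Culler and P. Shalen, Singular surfaces, mod 2
homology, and hyperbolic volume, I, Trans. Amer. Math. Soc. 362 (2010)
3463--3498.

\noindent [ABB] S. Alexander, I. D. Berg and R. Bishop, Geometric curvature
bounds in Riemannian manifolds with boundary, Trans. Amer. Math. Soc. 339
(1993) 703--716.

\noindent [BS] I. Biringer and J. Souto, Thick hyperbolic 3-manifolds with
bounded rank, arXiv:1708.01774.

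\noindent [BZ] M. Boileau and H. Zieschang, Heegaard genus of closed
orientable Seifert 3-manifolds, Invent. Math. 76 (1984) 455--468.

\noindent [Br] W. Breslin, Thick triangulations of hyperbolic $n$-manifolds,
Pacific J. Math. 241 (2009) 215--225.

\noindent [BH] M. Bridson and A. Haefliger, Metric spaces of non-positive
curvature, Springer, 1999.

\noindent [CaG] D. Calegari and D. Gabai, Shrinkwrapping and the taming of
hyperbolic 3-manifolds, J. Amer. Math. Soc. 19 (2006) 385--446.

\noindent [CG] A. Casson and C. Gordon, Reducing Heegaard splittings,
Topology Appl. 27 (1987) 275--283.

\noindent [FF] H. Federer and W. Fleming, Normal and integral currents, Ann.
of Math. 72 (1960) 458--520.

\noindent [He] J. Hempel, 3-Manifolds, Ann. of Math. Studies 86, Princeton
University Press, 1976.

\noindent [La] M. Lackenby, Heegaard splittings, the virtually Haken
conjecture and Property $(\tau)$, Invent. Math. 164 (2006) 317--359.

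\noindent [Li] T. Li, Rank and genus of 3-manifolds, J. Amer. Math. Soc. 26
(2013) 777--829.

\noindent [Ma] F. Maggi, Sets of finite perimeter and geometric variational
problems, Cambridge University Press, 2012.

\noindent [MMZ] J. Masters, W. Menasco and X. Zhang, Heegaard splittings and
virtually Haken Dehn filling, New York J. Math. 10 (2004) 133--150.

\noindent [PP] D. Panov and A. Petrunin, Sweeping out sectional curvature,
Geom. Topol. 18 (2014) 617--631.

\noindent [R] Yu. Reshetnyak, Inextensible mappings in a space of curvature
no greater than $K$, Siberian Math. J. 9 (1968) 683--689.

\noindent [SW] J. Schultens and R. Weidmann, On the geometric and the
algebraic rank of graph manifolds, Pacific J. Math. 231 (2007) 481--510.

\noindent [Sc] G. P. Scott, Finitely generated 3-manifold groups are finitely
presented, J. London Math. Soc. (2) 6 (1973) 437--440.

\noindent [So] T. Soma, Existence of ruled wrappings in hyperbolic
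3-manifolds, Geom. Topol. 10 (2006) 1173--1184.

\noindent [St] J. Stallings, A topological proof of Grushko's theorem on free
products, Math. Z. 90 (1965) 1--8.

\noindent [T] W. Thurston, Three dimensional manifolds, Kleinian groups and
hyperbolic geometry, Bull. Amer. Math. Soc. 6 (1982) 357--381.

\noindent [Z] M. Zevenbergen, Arithmetic hyperbolic manifolds with bounded
rank, arXiv:2610.18841.

\noindent [ZZ] X. Zhou and J. Zhu, Existence of hypersurfaces with prescribed
mean curvature I: generic min-max, Camb. J. Math. 8 (2020) 311--362.

\end{document}
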